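\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\gr}{\mathrm{gr}}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Free actions of homocyclic groups]{Free Actions of Homocyclic Groups on Products of Spheres}
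\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the rank conjecture for homocyclic groups of large exponent, at every prime. Namely, if $(\Z/p^e)^r$ acts freely on a finite complex homotopy equivalent to a product of $m$ spheres of total dimension $n$, and $e\ge 5\lceil\log_2 n\rceil+2$, then $r\le m$. Nothing is assumed about the dimensions of the individual spheres or about the action on homology. More generally, the rank is bounded by the order of growth of the mod $p$ homology of the loop space. The proof combines a Smith inequality for free loop spaces with a construction of central units for the algebra of chains on the based loop space. The case $e=1$ at odd primes is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

The topology of a space restricts the size of the groups which can act freely on it. For a product of $m$ spheres, the rank conjecture asserts that $(\Z/p)^r$ can act freely only if $r\le m$. The corresponding bound for almost free actions of a torus $(S^1)^r$ is a theorem of Allday and Halperin \cite{AH}. Their proof uses commutative cochain models over the rationals, and the lack of such models in characteristic $p$ is the basic difficulty for finite groups.

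The conjecture has been proved in several situations. Products of two spheres were treated by Conner \cite{Conner} and Heller \cite{Heller}. For spheres of equal dimension see Carlsson \cite{Carlsson}, Adem-Browder \cite{AB} and Yal\c{c}{\i}n \cite{Yalcin}, and for spheres whose dimensions are large compared to their differences see Okutan-Yal\c{c}{\i}n \cite{OY}. Two results allow arbitrary dimensions. Hanke \cite{Hanke} used tame homotopy theory to prove the conjecture when $p$ exceeds three times the total dimension. Recently VandeBogert \cite{V} proved it for $p=2$. For odd $p$, joint work with Walker announced in \cite{V} gives $r\le m(p-1)/\log_2p$.

Between $(\Z/p)^r$ and the torus lie the homocyclic groups $(\Z/q)^r$. There is accordingly a stable form of the conjecture, which asks for the bound $r\le m$ for \emph{all sufficiently large integers} $q$. (Actions of $(\Z/q)^r$ for arbitrarily large $q$ are the subject of the discrete degree of symmetry of Mundet i Riera \cite{Mundet}.) The theorems of Hanke and VandeBogert give the bound when $q$ has a large prime factor or is even. They do not apply when $q$ is a product of small odd primes, for instance a power of $3$.

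In this paper we prove the stable form, with an exponent which is only logarithmic in the dimension.

\begin{theorem}[Theorem \ref{thm:spheres}]\label{thm:intro}
Let $X$ be a finite CW complex homotopy equivalent to $S^{n_1}\times\cdots\times S^{n_m}$, where $n_i\ge1$, and put $n=n_1+\cdots+n_m$. Let $p$ be any prime. If $(\Z/p^e)^r$ acts freely on $X$ and
$$e\ge 5\lceil\log_2n\rceil+2,$$
then $r\le m$.
\end{theorem}

Consequently $r\le m$ for every free action of $(\Z/q)^r$ on $X$, once $q$ exceeds a constant depending only on $\dim X$ (Corollary \ref{cor:stable}). Linear actions show that the bound is attained when all $n_i$ are odd.

The proof uses little about spheres beyond the size of their loop space homology, and so it applies to other spaces as well.

\begin{theorem}[Theorem \ref{thm:growth}]\label{thm:intro2}
Let $X$ be a simply connected finite CW complex such that
$$\sum_{i\le d}\dim H_i(\Omega X;\F)=O(d^m).$$
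There is an explicit integer $j$ such that for every finite abelian $p$-group $G$ acting freely on $X$, the subgroup of $p^j$-th powers in $G$ is generated by $m$ elements.
\end{theorem}

Passing to $p^j$-th powers is \emph{necessary} in this generality, as the Lie group $G_2$ shows (Example \ref{ex:G2}).

Let us outline the argument. Put $Y=X/G$. The free loop space $LY$ has one component $L_gY$ for each $g\in G$. The group $\Z/p$ rotates the component $L_1Y$ of contractible loops, and its fixed set is the union of the $L_gY$ with $g^p=1$. We first prove a Smith inequality with control on degrees (Theorem \ref{thm:smith}): the homology of the fixed set in degrees at most $d$ is no larger than that of $L_1Y$ in degrees at most $pd+c$. Thus if $p^r$ of the fixed components have the same homology as $L_1Y$, then that homology grows at least like $d^r$. On the other hand it grows at most like $d^m$.

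It remains to compare the components. The homology of $LY$ is the Hochschild homology of the noncommutative dg algebra $U=C_*(\Omega Y)$. An element $g\in G$ is central in $H_0(U)$, but it need not be central in the derived sense. Our centrality theorem (Theorem \ref{thm:central}) says that \emph{a controlled power of $g$ lifts to a unit of the Hochschild cohomology of $U$}. Multiplication by this unit identifies the homology of the corresponding components.

We emphasize what is not proved. The rank conjecture for $(\Z/p)^r$ at a small odd prime does not follow from our results. For $e=1$ we obtain it only when each element is equivariantly homotopic to the identity (Corollary \ref{cor:gottlieb}). For odd $p$ one expects that $m$ can be replaced by the number of odd-dimensional spheres, as in \cite{Hanke}, and we do not obtain this refinement. For $p=2$, Theorem \ref{thm:intro} is contained in \cite{V}.

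The paper is organized as follows. The Smith inequality is proved in Section \ref{sec:smith}, and the centrality theorem in Section \ref{sec:central}. They are combined in Section \ref{sec:growth}. Products of spheres, including circle factors, are treated in Section \ref{sec:spheres}.

Throughout, homology and chains have coefficients in $\F$ unless stated otherwise. For a space $Z$ we write
$$B(Z;d)=\sum_{i\le d}\dim H_i(Z).$$
A free action on a CW complex is understood to permute the cells freely. Groups are written multiplicatively. For an abelian group $G$ we put $G^{(j)}=\{g^{p^j}:g\in G\}$, and $\rk G$ denotes the minimal number of generators.

\section{A Smith inequality for free loop spaces}\label{sec:smith}

The classical Smith inequality compares total Betti numbers, which are infinite for loop spaces. In this section we prove a version which keeps track of degrees. The point is that every cohomology class of the fixed set, multiplied by a suitable class of the cyclic group, extends explicitly up to terms of higher degree.

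The construction is a topological counterpart of the equivariant pair-of-pants operations of Seidel \cite{Seidel} and Shelukhin-Zhao \cite{SZ}. Thom classes are used in the same way in string topology \cite{CJ,GH}, and the resulting degree bound has the shape of Bott's index estimate for iterated geodesics \cite{Bott-iter}.

\subsection{Review of Steenrod's power construction}
Let $C=\Z/p$, and write $H_C^*(Z)=H^*(EC\times_CZ)$ for a $C$-space $Z$. Each $H^j(BC)$ is one-dimensional, and we fix a generator $w_j$. If $j$ is divisible by $p-1$, then $w_iw_j$ is a non-zero multiple of $w_{i+j}$ for every $i$.

Let $Z$ be any space, let $C$ permute the factors of $Z^p$ cyclically, and let $\Delta:Z\to Z^p$ be the diagonal. A class $\alpha\in H^i(Z)$ has an external power $P(\alpha)\in H^{pi}_C(Z^p)$. It satisfies
\begin{equation}\label{eq:steenrod}
\Delta^*P(\alpha)\equiv c_i\,w_{(p-1)i}\times\alpha \mod H^*(BC)\otimes H^{>i}(Z)
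\end{equation}
for a non-zero constant $c_i\in\F$. This is the statement that the Steenrod operation of degree zero is the identity and those of negative degree vanish; see \cite[Chapter VII]{SE}.

\subsection{Cutting a loop into $p$ loops}
Let $W\subset\R^N$ be open, and let $LW$ be the space of continuous maps $\R/\Z\to W$. The generator of $C$ acts on $LW$ by rotation through $1/p$. The map
$$\iota:LW\to LW,\qquad(\iota\gamma)(t)=\gamma(pt),$$
is a homeomorphism onto the fixed set. Giving its source the trivial action, we obtain
$$\iota^*:H_C^*(LW)\to H^*(BC)\otimes H^*(LW).$$

\begin{lemma}\label{lem:theta}
For every $\alpha\in H^i(LW)$ there exist $\Theta(\alpha)\in H_C^{pi+(p-1)N}(LW)$ and a non-zero $c\in\F$ such that
$$\iota^*\Theta(\alpha)\equiv c\,w_{(p-1)(i+N)}\times\alpha\mod H^*(BC)\otimes H^{>i}(LW).$$
\end{lemma}

\begin{proof}
Consider the representation
$$V=\Big\{(v_0,\dots,v_{p-1})\in(\R^N)^p:\sum_jv_j=0\Big\}$$
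of $C$, which has dimension $(p-1)N$. It is a sum of non-trivial complex characters for odd $p$, and a sum of sign representations for $p=2$. Hence it has a Thom class $\tau\in H_C^{(p-1)N}(V,V\setminus0)$, and the restriction of $\tau$ to the origin is a non-zero multiple $e(V)$ of $w_{(p-1)N}$.

For $\gamma\in LW$, let $b(\gamma)\in\R^N$ be the barycenter of the points $\gamma(j/p)$, $0\le j<p$, and put
$$v(\gamma)=\big(\gamma(j/p)-b(\gamma)\big)_{0\le j<p}\in V.$$
The map $b$ is invariant and $v$ is equivariant. Let $\epsilon(y)=\min\{1,\operatorname{dist}(y,\R^N\setminus W)\}$ for $y\in\R^N$, and define
$$\Lambda=\{\gamma:v(\gamma)=0\},\qquad\cN=\{\gamma:|v(\gamma)|<\epsilon(b(\gamma))\}.$$
Then $\Lambda$ is closed and invariant, and $\cN$ is an invariant open neighborhood of it.

For $\gamma\in\cN$, all the points $\gamma(j/p)$ lie in a ball contained in $W$. We can therefore define a loop $\kappa_j(\gamma)$ in $W$ which follows $\gamma|_{[j/p,(j+1)/p]}$ during the first half of the time, and returns along the straight segment during the second half. This gives an equivariant map
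$$\kappa=(\kappa_0,\dots,\kappa_{p-1}):\cN\to(LW)^p.$$
By excision,
$$v^*\tau\cup\kappa^*P(\alpha)\in H_C^{pi+(p-1)N}(\cN,\cN\setminus\Lambda)\cong H_C^{pi+(p-1)N}(LW,LW\setminus\Lambda).$$
Let $\Theta(\alpha)$ be the image of this class in $H_C^*(LW)$.

The image of $\iota$ lies in $\Lambda$, so $v\circ\iota=0$. Moreover $\kappa\circ\iota=\Delta\circ\rho$, where $\rho:LW\to LW$ runs a loop at double speed and then rests at its base point. Since $\rho$ is homotopic to the identity,
$$\iota^*\Theta(\alpha)=e(V)\cdot\Delta^*P(\alpha).$$
The result follows from \eqref{eq:steenrod}.
\end{proof}

\subsection{The inequality}
\begin{definition}
A space is called \emph{$N$-Euclidean} if it is homotopy equivalent to a connected open subset of $\R^N$, and \emph{Euclidean} if this holds for some $N$.
\end{definition}

\begin{example}\label{ex:euclid}
A connected covering space of a finite CW complex of dimension $D$ is $(2D+1)$-Euclidean. Indeed, it is homotopy equivalent to a countable locally finite simplicial complex of dimension $D$. Such a complex embeds as a closed subpolyhedron of $\R^{2D+1}$, and is a deformation retract of an open neighborhood.
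\end{example}

Suppose that $Y$ is connected and $\pi_1(Y)$ is abelian. Then the components of $LY$ are indexed by the elements $g\in\pi_1(Y)$, and we denote them by $L_gY$.

\begin{theorem}[Smith inequality]\label{thm:smith}
Let $Y$ be an $N$-Euclidean space with abelian fundamental group. For every $d\ge0$,
$$\sum_{g^p=1}B(L_gY;d)\le B\big(L_1Y;\,pd+(p-1)N\big).$$
\end{theorem}

\begin{proof}
We may assume that $Y$ is an open subset of $\R^N$. Let $F$ be the union of the $L_gY$ with $g^p=1$. The component $L_1Y$ is $C$-invariant and contains $\iota(F)$. Put $T=pd+(p-1)N$.

Take a homogeneous basis of $\bigoplus_{i\le d}H^i(F)$, and extend its elements by zero to $LY$. For a basis element $\alpha$ of degree $i$, consider
$$w_{p(d-i)}\cdot\Theta(\alpha)|_{L_1Y}\in H_C^T(L_1Y).$$
By Lemma \ref{lem:theta}, its pull-back to $BC\times F$ is a non-zero multiple of $w_{T-i}\times\alpha$ modulo $H^*(BC)\otimes H^{>i}(F)$. These pull-backs are linearly independent, as one sees by looking at the smallest $i$ occurring in a linear relation. Hence $B(F;d)\le\dim H_C^T(L_1Y)$.

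The periodic resolution for $C$ gives $\dim H^j(C;M)\le\dim M$ for every $\F[C]$-module $M$. By the Serre spectral sequence,
$$\dim H_C^T(L_1Y)\le\sum_{i\le T}\dim H^{T-i}\big(C;H^i(L_1Y)\big)\le B(L_1Y;T).$$
\end{proof}

\section{The loop algebra and the centrality theorem}\label{sec:central}

In general the components $L_gY$ have different homology. In this section we show that the difference disappears after $g$ is replaced by a suitable power. It is a familiar principle that iterated $p$-th powers become central, or survive a spectral sequence; see for instance Hopkins-Smith \cite{HS}. The usual argument gains one page for each $p$-th power. Working with cochains, we gain a constant \emph{factor} each time, and this is the source of the logarithm in Theorem \ref{thm:intro}.

\subsection{$p$-th powers in a filtered dg algebra}
\begin{definition}
Let $s_{-1}=s_0=1$ and $s_{j+1}=s_j+s_{j-1}$. For $n\ge1$, let $\lambda(n)$ be the least $j\ge0$ with $s_j\ge n$.
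\end{definition}
Since $s_{j+2}\ge2s_j$, we have
\begin{equation}\label{eq:lambda}
\lambda(n)\le2\lceil\log_2n\rceil.
\end{equation}

\begin{prop}\label{prop:lift}
Let $R$ be a dg algebra over $\F$, with differential $d$ of degree $1$. Let $R=F^0\supset F^1\supset\cdots\supset F^n=0$ be a filtration by subcomplexes with $F^aF^b\subset F^{a+b}$. Suppose that $z\in R$ has degree zero, that $dz\in F^1$, and that the class of $z$ is central in $H^*(\gr R)$. Then there is a cocycle $z'$ of degree zero such that
$$z'\equiv z^{p^{\lambda(n)}}\mod F^1.$$
\end{prop}

\begin{proof}
Let $\cE$ be the dg algebra of graded linear endomorphisms of $R$ preserving the filtration, with differential $\partial=[d,-]$. Let $\cE^c$ be the dg ideal of those which raise the filtration by at least $c$. We say that an element $x\in R$ of degree zero has \emph{type} $(s,c)$ if
$$dx\in F^s\qquad\text{and}\qquad\ad_x\in\partial\cE+\cE^c.$$

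Since we work over a field, $\cE/\cE^1=\prod_t\End(\gr^tR)$, and a chain map which vanishes on cohomology is null-homotopic. So the hypothesis says that $z$ has type $(1,1)$.

We claim that if $x$ has type $(s,c)$ with $1\le c\le s\le2c$, then there is an element $x'\equiv x^p$ modulo $F^s$ which has type $(s+c,s)$.

Put $a=\ad_x$, and write $a=\partial h+\phi$ with $\phi\in\cE^c$. We have $\partial\phi=\partial a=\ad_{dx}\in\cE^s$. Thus $a$ and $\phi$ are cohomologous cocycles in the dg algebra $\cE/\cE^s$, and so are their powers. In other words, for each $i\ge1$,
\begin{equation}\label{eq:powers}
a^i=\partial h_i+\phi^i+\psi_i,\qquad h_i\in\cE,\quad\psi_i\in\cE^s.
\end{equation}
Left and right multiplication by $x$ commute, and $a$ is their difference. In characteristic $p$ this gives
$$d(x^p)=\sum_{i=0}^{p-1}x^i(dx)x^{p-1-i}=a^{p-1}(dx),\qquad\ad_{x^p}=a^p.$$
Define $x'=x^p-h_{p-1}(dx)$. The correction term lies in $F^s$. Since $(\partial h_{p-1})(dx)=d\big(h_{p-1}(dx)\big)$, equation \eqref{eq:powers} gives
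$$dx'=\phi^{p-1}(dx)+\psi_{p-1}(dx)\in F^{s+(p-1)c}+F^{2s}\subset F^{s+c}.$$
Moreover $\ad_{x'}\equiv a^p$ modulo $\cE^s$, and $\phi^p\in\cE^{pc}\subset\cE^s$. Hence $\ad_{x'}\in\partial\cE+\cE^s$ by \eqref{eq:powers}. This proves the claim.

The pair $(s+c,s)$ again satisfies $s\le s+c\le2s$. Applying the claim $j$ times, we obtain an element of type $(s_j,s_{j-1})$ which is congruent to $z^{p^j}$ modulo $F^1$. For $j=\lambda(n)$ its differential lies in $F^n=0$.
\end{proof}

\subsection{Review of Hochschild homology and loop spaces}
Let $Y$ be a connected space whose fundamental group $G$ is finite and abelian. Let $\Gamma$ be a simplicial group with $B\Gamma$ weakly equivalent to $Y$, and let $U$ be its dg algebra of normalized chains. Then $H_*(U)$ is the Pontryagin algebra $H_*(\Omega Y)$, and $H_0(U)=\F[G]$. The components of $\Gamma$ give a $G$-grading on $U$, and hence on its Hochschild chains and cochains. We use three standard facts.

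\begin{enumerate}
\item[(H1)] $\HH_*(U,U)\cong H_*(LY)$, and the summand of $G$-degree $g$ corresponds to $H_*(L_gY)$ (Goodwillie \cite{Goodwillie}, Burghelea-Fiedorowicz \cite{BF}).
\item[(H2)] The Hochschild cochain complex $C^*(U,U)=\prod_{s\ge0}\Hom(U[1]^{\otimes s},U)$ is a dg algebra under cup product. Its cohomology $\HH^*(U,U)$ acts on $\HH_*(U,U)$ by cap product, compatibly with the $G$-gradings.
\item[(H3)] Let $M$ be an $\F[G]$-bimodule, regarded as a $U$-bimodule in degree zero. Then $\HH^s(U,M)\cong H^s(Y;M^{\ad})$, where $G$ acts on $M^{\ad}=M$ by conjugation.
\end{enumerate}

For (H3), recall that the Hochschild cochains of a discrete group are identified with its group cochains for the conjugation action. One applies this in each simplicial degree of $\Gamma$ and uses the Eilenberg-Zilber theorem.

\subsection{Centrality}
\begin{theorem}[Centrality]\label{thm:central}
Let $Y$ be a connected space with finite abelian fundamental group $G$, and let $n\ge1$. Suppose that $H^i(Y;M)=0$ for all $i>n$ and all $\F[G]$-modules $M$. Let $g\in G$ act trivially by conjugation on $H_t(\Omega Y)$ for all $t<n$, and put $h=g^{p^{\lambda(n)}}$. Then $\HH^0(U,U)$ contains a unit of $G$-degree $h$. In particular
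$$H_*(L_hY)\cong H_*(L_1Y)$$
as graded vector spaces.
\end{theorem}

\begin{proof}
Let $J^t\subset U$ be the subcomplex which is zero in degrees less than $t$, consists of the cycles in degree $t$, and is all of $U$ in higher degrees. Then $J^0=U$ and $J^aJ^b\subset J^{a+b}$. The natural maps $J^t/J^{t+1}\to H_t(U)$ are quasi-isomorphisms of $U$-bimodules, and together they form a map of algebras.

Filter $R=C^*(U,U)$ by $F^t=C^*(U,J^t)$. This filtration is multiplicative and compatible with the $G$-grading. It is complete, because $J^t$ vanishes in degrees less than $t$. Over a field the functor $C^*(U,-)$ is exact and preserves quasi-isomorphisms. So by (H3),
\begin{equation}\label{eq:gr}
H^i(\gr^tR)=\HH^{i+t}\big(U,H_t(U)\big)=H^{i+t}\big(Y;H_t(U)^{\ad}\big),
\end{equation}
where $H_t(U)$ is now placed in degree zero. The product on $H^*(\gr R)$ is the cup product with coefficients in the algebra $H_*(U)$. Since $G$ is abelian, $H^0(\gr^0R)=\F[G]$.

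The class $g\in H^0(\gr^0R)$ is represented by a Hochschild cochain with no inputs. Cup product with it on the left or on the right multiplies the values of a cochain by $g$ on that side. By hypothesis, $g$ is therefore central in $H^*(\gr(R/F^n))$. Represent $g$ by a cocycle of $\gr^0R$, lift it to $R/F^n$, and apply Proposition \ref{prop:lift}. We obtain a cocycle of $R/F^n$ whose class in $H^0(\gr^0R)$ is $h$.

By \eqref{eq:gr} we have $H^1(\gr^tR)=0$ for $t\ge n$, and hence $H^1(F^n)=0$ by completeness. So this cocycle lifts to a cocycle $z\in R$. Replacing $z$ by its component of $G$-degree $h$, we may assume that it is homogeneous.

The class of $z^{|G|}$ in $H^0(\gr^0R)$ is $1$. Thus $z^{|G|}$ is cohomologous to $1+y$ for a cocycle $y\in F^1$, and $1+y$ is invertible by completeness. Hence $[z]$ is a unit. The last assertion follows from (H1) and (H2).
\end{proof}

\section{Free actions and the growth of loop space homology}\label{sec:growth}

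In this section we combine the two theorems above. We work with the quotient space of the action, and we allow it to be Euclidean rather than finite. This extra generality will take care of circle factors in Section \ref{sec:spheres}.

Throughout the section, $Y$ is a Euclidean CW complex whose fundamental group $G$ is a finite abelian $p$-group, and $X$ is its universal cover. We assume that $H_*(X)$ is finite dimensional and vanishes above degree $n$, where $n\ge1$. The basic example is $Y=X/G$ for a free action on a simply connected finite complex $X$.

\subsection{The quotient space}
\begin{lemma}\label{lem:quotient}
The total Betti number $b(Y)=\dim H_*(Y)$ is finite, and $H^i(Y;M)=0$ for all $i>n$ and all $\F[G]$-modules $M$. Moreover,
\begin{equation}\label{eq:upper}
B(L_1Y;d)\le b(Y)\,B(\Omega X;d).
\end{equation}
\end{lemma}

\begin{proof}
The augmentation ideal of $\F[G]$ is nilpotent. So every $\F[G]$-module has a finite filtration whose quotients are trivial modules, and we use this repeatedly.

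Each $H_i(Y)$ is finite dimensional by the spectral sequence $H_i(G;H_j(X))\Rightarrow H_{i+j}(Y)$. Since $Y$ is Euclidean, there is a largest $t$ with $H_t(Y)\ne0$. Then $H_i(Y;M)$ and $H^i(Y;M)$ vanish for all $i>t$ and all $M$. In particular, the inclusion of the invariants $\F\to\F[G]$ induces an injection
$$H_t(Y)\to H_t(Y;\F[G])=H_t(X).$$
Hence $t\le n$.

The evaluation map $L_1Y\to Y$ is a fibration with fiber $\Omega X$. In its Serre spectral sequence, $\dim H_i(Y;H_j(\Omega X))\le\dim H_i(Y)\cdot\dim H_j(\Omega X)$. This gives \eqref{eq:upper}.
\end{proof}

\begin{prop}\label{prop:criterion}
Suppose that $B(\Omega X;d)=O(d^m)$. Let $E\cong(\Z/p)^r$ be a subgroup of $G$ such that $H_*(L_hY)\cong H_*(L_1Y)$ for every $h\in E$. Then $r\le m$.
\end{prop}

\begin{proof}
Let $Y$ be $N$-Euclidean. By Theorem \ref{thm:smith},
$$p^r\,B(L_1Y;d)\le B\big(L_1Y;\,pd+(p-1)N\big).$$
The numbers $d_i=(p^i-1)N$ satisfy $d_0=0$ and $d_{i+1}=pd_i+(p-1)N$. Since $B(L_1Y;0)=1$, induction and \eqref{eq:upper} give
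$$p^{ri}\le B(L_1Y;d_i)\le b(Y)\,B(\Omega X;d_i)=O(p^{mi}).$$
Now let $i\to\infty$.
\end{proof}

For some actions the hypothesis holds without taking powers.

\begin{cor}\label{cor:gottlieb}
Let $(\Z/p)^r$ act freely on a simply connected finite complex $X$ with $B(\Omega X;d)=O(d^m)$. If each element is equivariantly homotopic to the identity of $X$, then $r\le m$.
\end{cor}

\begin{proof}
An equivariant homotopy from the identity to $h$ descends to a section of $L_hY\to Y$, where $Y$ is the quotient. Concatenation with this section is a fiber homotopy equivalence $L_1Y\to L_hY$.
\end{proof}

\subsection{The rank bound}
\begin{theorem}\label{thm:growth}
Suppose that $B(\Omega X;d)=O(d^m)$. Let $\mu\ge1$ be an upper bound for the number of generators of the Pontryagin algebra $H_*(\Omega X)$ in degrees less than $n$. Then
$$\rk G^{(j)}\le m\qquad\text{for all }j\ge\lceil\log_p\mu\rceil+\lceil\log_pn\rceil+\lambda(n).$$
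\end{theorem}

\begin{proof}
Identify $\Omega X$ with the identity component of $\Omega Y$. Then $G$ acts on the connected graded algebra $H_*(\Omega X)$ by conjugation. Let $I$ be its augmentation ideal, and put $a=\lceil\log_p\mu\rceil$ and $b=\lceil\log_pn\rceil$.

Let $g\in G$. It acts unipotently on the part of $I/I^2$ in degrees less than $n$, which has dimension at most $\mu$. Since $g^{p^a}-1=(g-1)^{p^a}$, the element $g_1=g^{p^a}$ acts trivially there. It follows that $g_1$ acts trivially on every $I^i/I^{i+1}$ in degrees less than $n$. As $I^n$ vanishes in these degrees, so does $(g_1-1)^n$. Hence $g_2=g_1^{p^b}$ acts trivially on $H_t(\Omega X)$ for $t<n$.

We have $H_t(\Omega Y)=H_t(\Omega X)\cdot\F[G]$, and $G$ is abelian. So $g_2$ also acts trivially on $H_t(\Omega Y)$ for $t<n$. By Lemma \ref{lem:quotient}, Theorem \ref{thm:central} applies to $g_2$. We conclude that
$$H_*(L_hY)\cong H_*(L_1Y)\qquad\text{for every }h\in G^{(a+b+\lambda(n))}.$$
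Apply Proposition \ref{prop:criterion} to $E=\{h\in G^{(j)}:h^p=1\}$, which has the same rank as $G^{(j)}$.
\end{proof}

\begin{example}\label{ex:G2}
Let $K$ be a simply connected compact Lie group of rank $m$. By Bott \cite{Bott-Lie}, the integral homology of $\Omega K$ is torsion-free. Its Poincar\'e series is therefore that of a polynomial ring on $m$ generators, over any field. By Theorem \ref{thm:growth}, if $(\Z/p^e)^r$ acts freely on a finite complex homotopy equivalent to $K$ and $e$ is large enough, then $r\le m$. A maximal torus shows that this is sharp.

The group $G_2$ has rank $2$, but it contains $(\Z/2)^3$ by Borel-Serre \cite{BorelSerre}, and this subgroup acts freely by translation. So Theorem \ref{thm:growth} fails for $j=0$. By Proposition \ref{prop:criterion}, the components of the free loop space of $G_2/(\Z/2)^3$ do not all have the same mod $2$ homology.
\end{example}

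\section{Products of spheres}\label{sec:spheres}

We now apply Theorem \ref{thm:growth} to products of spheres. Let $X$ be a finite CW complex with
$$X\simeq S^{n_1}\times\cdots\times S^{n_m},\qquad m\ge1,\quad n_i\ge1,\quad n=n_1+\cdots+n_m.$$
Let $l$ be the number of circle factors. The universal cover $\widetilde X$ is homotopy equivalent to the product of the other $m-l$ spheres. By Bott-Samelson \cite{BS}, $H_*(\Omega S^k)$ is the tensor algebra on one generator of degree $k-1$ for $k\ge2$. Hence the algebra $H_*(\Omega\widetilde X)$ is generated by $m-l$ elements, and
\begin{equation}\label{eq:loops}
B(\Omega\widetilde X;d)\le(d+1)^{m-l}.
\end{equation}

\subsection{Removing the circle factors}
\begin{lemma}\label{lem:circles}
Suppose that $G=(\Z/p^f)^r$, with $f\ge1$, acts freely on $X$ and trivially on $\pi_1(X)=\Z^l$. Then $X/G$ has a connected covering space $Y$ whose fundamental group $A$ is a finite abelian $p$-group with
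$$\rk A^{(f-1)}\ge r-l.$$
\end{lemma}

\begin{proof}
The group $\Pi=\pi_1(X/G)$ is a central extension of $G$ by $\Z^l$. Its commutator defines a bi-additive map $G\times G\to\Z^l$, which vanishes because $G$ is finite. So $\Pi$ is abelian, and $\Pi\cong\Z^l\times A$, where $A$ is its torsion subgroup. The group $A$ injects into $G$, so it is a $p$-group.

The group $\Pi^{(f-1)}\cong\Z^l\times A^{(f-1)}$ surjects onto $G^{(f-1)}\cong(\Z/p)^r$, which gives the inequality. Take $Y=\widetilde X/A$.
\end{proof}

By Example \ref{ex:euclid}, this space $Y$ satisfies the standing assumptions of Section \ref{sec:growth}, with universal cover $\widetilde X$.

To arrange the hypothesis of the lemma, note that an element of order $p^c>1$ in $\GL_l(\Z)$ has a primitive $p^c$-th root of unity as an eigenvalue. Therefore
\begin{equation}\label{eq:order}
p^{c-1}(p-1)\le l.
\end{equation}

\subsection{Homocyclic $p$-groups}
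\begin{theorem}\label{thm:spheres}
If $G=(\Z/p^e)^r$ acts freely on $X$ and $e\ge5\lceil\log_2n\rceil+2$, then $r\le m$.
\end{theorem}

\begin{proof}
Put $L=\lceil\log_2n\rceil$, so that $l\le m\le n\le2^L$. By \eqref{eq:order}, the subgroup $G^{(L+1)}$ acts trivially on $\pi_1(X)$. It is isomorphic to $(\Z/p^f)^r$ with $f=e-L-1\ge4L+1$. Let $Y$ and $A$ be given by Lemma \ref{lem:circles} for this subgroup.

We apply Theorem \ref{thm:growth} to $Y$, with $\mu=m$ and with the order of growth $m-l$ given by \eqref{eq:loops}. By \eqref{eq:lambda},
$$\lceil\log_pm\rceil+\lceil\log_pn\rceil+\lambda(n)\le4L\le f-1.$$
Hence $r-l\le\rk A^{(f-1)}\le m-l$.
\end{proof}

\begin{remark}
The proof uses only that $X/G$ has the homotopy type of a finite complex. This holds for every closed topological manifold. So the theorem also applies to arbitrary continuous free actions on $S^{n_1}\times\cdots\times S^{n_m}$.
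\end{remark}

\subsection{The stable rank conjecture}
To pass from prime powers to arbitrary integers, we must also deal with large primes. That case is due to Hanke \cite{Hanke}, with a much better bound than the one below. We derive what we need from Theorem \ref{thm:smith}, so that the argument is self-contained.

\begin{cor}\label{cor:stable}
For every $D$ there is an integer $q_0$ with the following property. If $\dim X\le D$, $q\ge q_0$, and $(\Z/q)^r$ acts freely on $X$, then $r\le m$.
\end{cor}

\begin{proof}
Suppose that $r>m$. We have $m\le n\le D$, and we must bound $q$ in terms of $D$. Theorem \ref{thm:spheres} bounds the exponent with which each prime occurs in $q$. It remains to bound the primes.

Let $p>m+1$ divide $q$. By \eqref{eq:order}, the subgroup $(\Z/p)^r$ acts trivially on $\pi_1(X)$. Put $k=m-l$. By Lemma \ref{lem:circles}, after passing to a further cover, we obtain a space $Y=\widetilde X/A$ with $A\cong(\Z/p)^{k+1}$. It is $N$-Euclidean for $N=2D+1$. Theorem \ref{thm:smith} with $d=0$, together with \eqref{eq:upper} and \eqref{eq:loops}, gives
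$$p^{k+1}\le B\big(L_1Y;(p-1)N\big)\le b(Y)\,(pN)^k.$$
The homology of $Y$ vanishes above degree $n$. So the spectral sequence of the covering $\widetilde X\to Y$ gives
$$b(Y)\le\dim H_*(\widetilde X)\cdot\sum_{i\le n}\dim H_i(A;\F)=2^k\binom{n+k+1}{n}.$$
Hence $p\le(2N)^k\binom{n+k+1}{n}$, which is bounded in terms of $D$.
\end{proof}

\end{document}
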